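\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate[1]{label=(\roman*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Opp}{\mathcal{O}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Nb}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{thmi}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
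\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Bounded Cohomology of Lattices at Twice the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the real bounded cohomology of every lattice in a semi-simple group of rank $r\geq 1$ is infinite-dimensional in degree~$2r$. For instance, $H_b^{2n-2}(\SL_n(\Z);\R)$ is infinite-dimensional for all $n\geq 2$. Hence Monod's rigidity theorem below twice the rank is sharp for every lattice to which it applies. The classes are obtained by integrating over the flats that join two apartments at infinity, against functions satisfying the shuffle relations of the Weyl group.
\end{abstract}
\maketitle

\section{Introduction}

By Gromov's mapping theorem~\cite{Gr82}, the bounded cohomology $H_b^\ast$ of a connected CW-complex is that of its fundamental group. Using groupoids, Blank~\cite{Bl16} extended this reduction to a large class of pairs of not necessarily connected spaces. What remains is to understand the bounded cohomology of the groups themselves, and in degrees above three this is a notoriously difficult problem.

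Lattices in semi-simple groups are a central test case, and they display two opposite kinds of behaviour. In rank one, there is an abundance of bounded classes: already $H_b^2(\,\cdot\,;\R)$ is infinite-dimensional for free groups~\cite{Br81}, for hyperbolic surface groups~\cite{BG88} and more generally for lattices in Lie groups of rank one~\cite{Fu98}. In higher rank, Burger and Monod~\cite{BM99,BM02} discovered that these classes disappear, and this is the source of many rigidity theorems. Monod later showed that the range of rigidity grows with the rank:

\begin{thm*}[Monod~\cite{Mo10}]
Let $G$ be the group of points of a connected, simply connected, almost simple algebraic group of rank $r$ over a local field and let $\Gamma<G$ be a lattice. Then the restriction map $H^q_{cb}(G;\R)\longrightarrow H_b^q(\Gamma;\R)$ is an isomorphism for all $q<2r$.
\end{thm*}

Here $H^\ast_{cb}$ denotes continuous bounded cohomology. The theorem leaves open whether the bound $2r$ is a limitation of the method or whether rigidity really ends there; see~\cite{CRH26} for a recent discussion of the situation in higher degrees. As far as we know, no lattice in a simple group of rank at least two was known to have infinite-dimensional real bounded cohomology in any degree. We show that rigidity always ends in degree $2r$. Semi-simple groups may have factors over arbitrary local fields (Definition~\ref{d:ss}), and lattices need not be uniform or irreducible.

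\begin{thmi}[Theorem~\ref{t:main} and Corollary~\ref{c:lie}]\label{t:i1}
Let $\Gamma$ be a lattice in a semi-simple group of rank $r\geq1$, or in a connected semi-simple Lie group with finite centre and real rank $r\geq 1$. Then
\[
 H_b^{2r}(\Gamma;\R)
\]
has an infinite-dimensional subspace on which the canonical semi-norm is a norm.
\end{thmi}

The first example in higher rank is $H_b^4(\SL_3(\Z);\R)$. The proof also works with unitary coefficients, so the vanishing theorems of~\cite{Mo10} are sharp as well:

\begin{thmi}[Corollaries~\ref{c:rank} and~\ref{c:unitary}]\label{t:i2}
Let $G$ be a semi-simple group of rank~$r$. Then $H^{2r}_{cb}(G;\pi)\neq 0$ for some irreducible unitary representation $\pi$ that is non-trivial on every simple factor. For every lattice $\Gamma<G$, the smallest $q$ with $H_b^q(\Gamma;\ell^2(\Gamma))\neq0$ is $q=2r$.
\end{thmi}

Amenability is characterised by the vanishing of bounded cohomology with all dual coefficients, for groupoids just as for groups~\cite[Section~6]{Bl16}. Together with rank rigidity, Theorem~\ref{t:i1} shows that in non-positive curvature real coefficients are enough: a closed non-positively curved manifold is either flat or has a finite cover whose real bounded cohomology is infinite-dimensional in some degree (Corollary~\ref{c:npc}).

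The proof of Theorem~\ref{t:i1} starts from the principle that bounded cohomology can be calculated relative to a family of pieces which it does not see. In~\cite{Bl16}, these are amenable subgroupoids. Here, following Monod~\cite{Mo10}, they are the intersections of two parabolic subgroups. This identifies classes in degree $2r$ with \emph{bounded cross-ratios}, which are certain bounded functions of two apartments of the Tits building (Theorem~\ref{t:cr}). This part is Monod's argument, continued by one degree.

The new part is the construction of such cross-ratios. Let $W$ be the Weyl group. The chambers of two apartments in general position are joined by $|W|^2$ maximal flats, and we form the alternating sum of the integrals of a function over these flats. The difficulty is that the result has to stay bounded when the pair of apartments degenerates. We show that it does if the function is \emph{primitive}, i.e., satisfies the shuffle relations of $W$ (Definition~\ref{d:prim}). The estimate takes the following form, in which the lattice plays no role:

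\begin{thmi}[Integrability Theorem, Theorem~\ref{t:int}]\label{t:i3}
Let $G$ be almost simple and let $\theta$ be a primitive test function on the space of pairs of opposite chambers. Then there is a constant $C$ such that for the fundamental cycles $z,z'$ of any two apartments
\[
 \int_G \bigl|\langle g\theta, z\otimes z'\rangle\bigr|\,dg\leq C .
\]
\end{thmi}

In rank one, primitive means antisymmetric. The construction then goes back to Brooks~\cite{Br81} and to Barge and Ghys~\cite{BG88}; see also~\cite{BM02b} for unitary coefficients and~\cite{DFH26} for recent work on classes defined by differential forms. For products of rank one groups, it is a cross product of these. For $\SL_3$, however, the signs given by orienting the flats do not satisfy the shuffle relations, and one has to use the signs of an iterated Lie bracket instead. The relations themselves are known in combinatorics: they define the Lie elements of a hyperplane arrangement, as studied by Aguiar and Mahajan~\cite{AM17}.

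\subsection*{Structure of the Article}
\emph{Section 2} fixes notation for semi-simple groups and their buildings. In \emph{Section 3}, we describe bounded cohomology in degree~$2r$ by cross-ratios. Primitive test functions are introduced in \emph{Section 4}, and Theorem~\ref{t:i3} is proved in \emph{Section 5}. In \emph{Section 6}, we construct cross-ratios whose mass is concentrated near a compact part of a single flat. These are used in \emph{Section 7} to deduce Theorems~\ref{t:i1} and~\ref{t:i2}.

\section{Semi-Simple Groups and Buildings}

\subsection{Basics about Semi-Simple Groups}
Everything in this subsection is standard and can be found in~\cite[\S\S20--21]{Bo91}, \cite[Chapter~I]{Ma91} and~\cite{AB08}.

\begin{defn}\label{d:ss}
A \emph{semi-simple group} is a product $G=G_1\times\dots\times G_m$ with $m\geq1$ and $G_i=\mathbf G_i(k_i)$, where $k_i$ is a local field and $\mathbf G_i$ is a connected, simply connected, almost $k_i$-simple group of $k_i$-rank $r_i\geq1$. The \emph{rank} of $G$ is $r=r_1+\dots+r_m$. If $m=1$, we call $G$ \emph{almost simple} and omit the index.
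\end{defn}

The following objects are chosen factor by factor. Let $A<G$ be the group of points of a maximal split torus, with centraliser $Z$, normaliser $N$ and Weyl group $W=N/Z$. Let $P^\pm=Z\ltimes U^\pm$ be opposite minimal parabolic subgroups and let $\Pi$ be the set of simple roots. For $I\subset\Pi$, we have the parabolic subgroup $P_I\supset P^+$ and the compact space $B_I=G/P_I$. For an indivisible root $\beta$, let $U_\beta$ be the root group with Lie algebra $\mathfrak g_\beta+\mathfrak g_{2\beta}$. Homogeneous spaces always carry their invariant measure class.

The points of $B_I$ are simplices of the Tits building, with $r-|I|$ vertices each. Thus $B:=B_\emptyset$ is the set of chambers and $B_\Pi$ consists of the empty simplex. Let $c_\pm$ be the chamber fixed by $P^\pm$, let $\Opp\subset B\times B$ be the set of pairs of opposite chambers and set $o=(c_+,c_-)$. If an apartment containing a chamber $d$ is given, we write $-d$ for the opposite chamber in this apartment.

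\begin{rem}\label{r:facts}
We will use the following facts.
\begin{enumerate}
\item The group $G$ is transitive on $\Opp$, the stabiliser of $o$ is $Z$, and $Z/A$ is compact. Each pair in $\Opp$ lies in a unique apartment. This apartment belongs to the unique maximal split torus that fixes the pair.
\item The map $u\longmapsto uc_+$ is an open analytic embedding of $U^-$ onto the set of chambers opposite to $c_-$, and this set is conull. For $\alpha\in\Pi$, we have $U^-\cap P_{\{\alpha\}}=U_{-\alpha}$. The same holds with all signs reversed.
\item Let $d,d'$ be adjacent chambers of an apartment and let $\beta$ be the indivisible root that is positive on $d$ and negative on $d'$. Then $U_\beta$ acts simply transitively on the chambers different from $d$ that contain the panel $d\cap d'$.
\item The centre of $G_i$ is finite and acts trivially on $B$. It contains every proper normal subgroup of $G_i$. Proper Zariski closed subsets of $G_i$ are null sets.
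\end{enumerate}
\end{rem}

For a simplex $\tau$ and a chamber $d$, let $\proj_\tau d$ be the chamber containing~$\tau$ that is closest to $d$. It lies on a minimal gallery from $d$ to any chamber containing $\tau$. In an apartment containing $\tau$ and $d$, it is on the same side as~$d$ of each wall through $\tau$, and on the same side as $\tau$ of all other walls.

\subsection{Apartment Cycles}
We order the vertices of each simplex by their types and use the augmented real chain complex of the building. A \emph{cycle} will always be top-dimensional unless stated otherwise. It is a finitely supported function $z$ on $B$ whose sum over the chambers containing any given panel is zero. We write $\langle\psi,z\rangle=\sum_b z(b)\psi(b)$, and similarly for other chains and for functions on $B\times B$.

\begin{defn}
For $p=(b,c)\in\Opp$, the \emph{apartment cycle} $z(p)=z(b,c)$ is the sum of the chambers of the apartment containing $p$, with alternating signs, such that $b$ has coefficient $1$. For $y=(p,p')\in\Opp^2$, we set $\zeta(y)=z(p)\otimes z(p')$.
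\end{defn}

We need the Solomon--Tits theorem in the following equivariant form. A pair $(c,\sigma)$ is called \emph{generic} if $c$ is a chamber and $\sigma$ is a (possibly empty) face of a chamber opposite to $c$.

\begin{lemma}\label{l:cone}
There are chains $\eta_c(\sigma)$, defined for all generic pairs $(c,\sigma)$ in which $\sigma$ is not a chamber, such that
\[
 \partial\eta_c(\sigma)=\sigma-\eta_c(\partial\sigma)\quad\text{and}\quad \eta_{gc}(g\sigma)=g\eta_c(\sigma)\quad\text{for all }g\in G.
\]
Moreover, $z(b,c)=b-\eta_c(\partial b)$ for all $(b,c)\in\Opp$. In particular, if $z$ is a cycle and $c$ is opposite to all chambers in its support, then
\begin{equation}\label{e:decomp}
 z=\sum_{b} z(b)\cdot z(b,c).
\end{equation}
\end{lemma}
\begin{proof}
Let $(b,c)\in\Opp$ and let $\sigma$ be a proper face of $b$. Let $\Hull(c,\sigma)$ be the union of the closed chambers on minimal galleries from $c$ to $\proj_\sigma c$. Inside the apartment of $(b,c)$, this is the intersection of the half-apartments containing $c$ and $\proj_\sigma c$. It does not contain $b$, since $\proj_\sigma c\neq b$, and so it is contractible. We have $\Hull(c,\tau)\subset\Hull(c,\sigma)$ for $\tau\subset\sigma$. A minimal gallery is determined by its ends and its type, so the stabiliser of $(c,\sigma)$ fixes $\Hull(c,\sigma)$ pointwise.

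We construct $\eta_c(\sigma)$ with support in $\Hull(c,\sigma)$ by induction on $\dim\sigma$. The generic pairs with $\sigma$ of a given type form a single $G$-orbit. For one pair in this orbit, $\sigma-\eta_c(\partial\sigma)$ has boundary zero and thus bounds a chain $\eta_c(\sigma)$ in $\Hull(c,\sigma)$. This chain is fixed by the stabiliser of the pair, so the choice extends equivariantly.

Finally, $b-\eta_c(\partial b)$ is a cycle in the apartment of $(b,c)$ with coefficient $1$ at~$b$. Hence it equals $z(b,c)$, and \eqref{e:decomp} follows from $\partial z=0$.
\end{proof}

\section{Bounded Cohomology and Cross-Ratios}

In this section, we identify the first degree of bounded cohomology that is not covered by Monod's vanishing theorem. The method is that of~\cite{Mo10}. We give the proofs since we need the resulting description explicitly.

\subsection{Coefficient Modules}
A \emph{coefficient module} $V$ is the dual of a separable real Banach space with a continuous isometric action. If $X$ is a standard measure space with a non-singular action, the space $L^\infty(X;V)$ of classes of bounded weak-$\ast$ measurable maps is again a coefficient module. So are invariant weak-$\ast$ closed subspaces and the corresponding quotients. The following holds for all second countable locally compact groups $G$.

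\begin{thm}[{\cite[Sections 7.5, 8.2 and 10.1]{Mo01}}]\label{t:tools}\hfill
\begin{enumerate}
\item The Banach complex $L^\infty(G^{\ast+1};V)^G$ calculates $H^\ast_{cb}(G;V)$ with its semi-norm. A short exact sequence of coefficient modules with weak-$\ast$ continuous maps induces a short exact sequence of these complexes.
\item If $Q<G$ is closed and $V$ is a coefficient $Q$-module, then $H^\ast_{cb}(Q;V)$ is isometrically isomorphic to $H^\ast_{cb}(G;L^\infty(G;V)^Q)$. If $V$ is a coefficient $G$-module, then $L^\infty(G;V)^Q\cong L^\infty(G/Q;V)$.
\item If $R$ is a closed amenable normal subgroup of $G$, then $H^\ast_{cb}(G;V)\cong H^\ast_{cb}(G/R;V^R)$.
\end{enumerate}
\end{thm}

From now on, $G$ is again semi-simple of rank $r$.

\begin{defn}
A coefficient $G$-module is \emph{totally ergodic} if for each $i$, no non-zero vector is fixed by a non-compact closed subgroup of $G_i$.
\end{defn}

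\begin{exa}\label{e:hm}
By the Howe--Moore theorem~\cite{HM79}, a continuous orthogonal representation on a separable Hilbert space is totally ergodic as soon as no~$G_i$ fixes a non-zero vector.
\end{exa}

\begin{lemma}\label{l:acyclic}
Let $V$ be totally ergodic and $(I,J)\neq(\Pi,\Pi)$. Then we have $H^q_{cb}(G;L^\infty(B_I\times B_J;V))=0$ for all $q\geq0$.
\end{lemma}
\begin{proof}
The image of $\Opp$ in $B_I\times B_J$ is a conull orbit $G/Q$. Here $Q$ is the intersection of two parabolic subgroups containing $A$, at least one of which is proper. Let $R$ be the split radical of a proper one. It is closed and solvable, and it contains a non-compact closed subgroup of $A\cap G_i$ for some $i$. Therefore $Q\cap R$ is a closed amenable normal subgroup of $Q$ with $V^{Q\cap R}=0$. The claim follows from Theorem~\ref{t:tools}(ii) and (iii).
\end{proof}

\subsection{The Resolution from the Building}
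For a $G$-map between homogeneous spaces, preimages of null sets are null. Hence the following is well-defined.

\begin{defn}[Bounded cross-ratios]
Let $V$ be a coefficient $G$-module. For $\psi\in L^\infty(B\times B;V)$, define $\widehat\psi\in L^\infty(\Opp^2;V)$ by $\widehat\psi(y)=\langle\psi,\zeta(y)\rangle$. We call $\widehat\psi$ a \emph{bounded cross-ratio} and write $\CR(V)$ for the space of all of them. The map $\psi\longmapsto\widehat\psi$ is equivariant and weak-$\ast$ continuous, so $\CR(V)$ with the quotient norm is a coefficient module.
\end{defn}

For $0\leq q\leq 2r$, set
\[
 T^q=\bigoplus_{|I|+|J|=2r-q}L^\infty(B_I\times B_J;V).
\]
The simplicial coboundaries in the two variables define a double complex, and $T^\ast$ is its total complex. Note that $T^0=V$ and $T^{2r}=L^\infty(B\times B;V)$.

\begin{prop}\label{p:exact}
The sequence
\[
0\longrightarrow V\longrightarrow T^1\longrightarrow\cdots\longrightarrow T^{2r}\longrightarrow\CR(V)\longrightarrow0
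\]
is exact.
\end{prop}
\begin{proof}
Fix a probability measure $\nu$ on $B$ in the invariant class. For cochains in one variable, set
\[
 (h\psi)(\sigma)=\int_B\langle\psi,\eta_c(\sigma)\rangle\,d\nu(c).
\]
The generic pairs of each type form a conull orbit, and on this orbit $\eta_c(\sigma)$ is a fixed linear combination of simplices that depend equivariantly on $(c,\sigma)$. Thus $h$ is well-defined and bounded on $L^\infty$-cochains. By Lemma~\ref{l:cone}, it is a homotopy from the identity to the cochain map which is zero below the top degree and is given in the top degree by $\psi\longmapsto\int_B\langle\psi,z(\,\cdot\,,c)\rangle\,d\nu(c)$.

We apply this in both variables. It follows that the identity of $T^\ast$ is homotopic to the map which is zero in degrees below $2r$ and sends $\psi\in T^{2r}$ to
\[
 (b,b')\longmapsto\iint\widehat\psi\bigl((b,c),(b',c')\bigr)\,d\nu(c)\,d\nu(c').
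\]
So $T^\ast$ is exact below degree $2r$, and $\psi\in T^{2r}$ is a coboundary if $\widehat\psi=0$. Conversely, coboundaries vanish on products of two cycles.
\end{proof}

\begin{thm}\label{t:cr}
Let $V$ be a totally ergodic coefficient module. Then $H^q_{cb}(G;V)=0$ for $q<2r$, and there is an isomorphism of topological vector spaces
\[
 H^{2r}_{cb}(G;V)\cong\CR(V)^G .
\]
In particular, the semi-norm on $H^{2r}_{cb}(G;V)$ is a norm.
\end{thm}
\begin{proof}
We split the sequence of Proposition~\ref{p:exact} into short exact sequences $0\to V_j\to T^j\to V_{j+1}\to0$ of coefficient modules, where $1\leq j\leq 2r$, $V_1=V$ and $V_{2r+1}=\CR(V)$. By Lemma~\ref{l:acyclic}, we have $V_j^G=0$ for $j\leq2r$, and the connecting maps $H^q_{cb}(G;V_{j+1})\longrightarrow H^{q+1}_{cb}(G;V_j)$ are bijective.

They are also homeomorphisms. Indeed, consider the Banach space of $q$-cochains with values in $T^j$ whose coboundary has values in $V_j$. It maps onto the $q$-cocycles for $V_{j+1}$ and onto the $(q+1)$-cocycles for $V_j$. These two maps induce the connecting map, and both are open by the open mapping theorem. Hence $H^q_{cb}(G;V)\cong V_{q+1}^G$ for all $q\leq2r$.
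\end{proof}

\section{Primitive Test Functions}\label{s:prim}

We now introduce the shuffle relations and show that they force cancellation on all pairs of cycles that are fixed by a one-parameter subgroup of $A$. In this section, $G=\mathbf G(k)$ is almost simple.

\subsection{The Shuffle Relations}
We realise $B$ as the set of $k$-points of a closed subvariety of $\mathbb P(k^n)$, equivariantly for a representation of $\mathbf G$ in which $A$ acts diagonally. We give $k^n$ the maximum norm. The distance of two points of~$B$ is the least distance between unit vectors representing them, and products carry the maximum metric. These metrics are locally bi-Lipschitz equivalent to those coming from analytic charts. In particular, compact subsets of $G$ act by uniformly bi-Lipschitz maps.

\begin{defn}\label{d:prim}\hfill
\begin{enumerate}
\item A real function $\mu$ on the chambers of an apartment $\Sigma$ satisfies the \emph{shuffle relations} if for each non-empty simplex $\tau$ of $\Sigma$ and each chamber $e\supset\tau$ of $\Sigma$
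\[
 \sum_{d\in\Sigma,\ \proj_\tau d=e}\mu(d)=0 .
\]
\item A \emph{test function} is a Lipschitz function $\theta\colon B\times B\longrightarrow\R$ whose support is contained in the open set $\Opp$. It is \emph{primitive} if on every apartment the function $d\longmapsto\theta(d,-d)$ satisfies the shuffle relations.
\end{enumerate}
\end{defn}

The primitive test functions form a vector space on which $G$ acts by $(g\theta)(p)=\theta(g^{-1}p)$.

\begin{exa}
If $r=1$, then $\theta$ is primitive if and only if $\theta(b,c)=-\theta(c,b)$. For $\SL_n$, the chambers of an apartment are the orderings of $n$ letters, and the fibres of $\proj_\tau$ are sets of shuffles. For $n=3$, the coefficients of
\[
 [x_1,[x_2,x_3]]=x_1x_2x_3-x_1x_3x_2-x_2x_3x_1+x_3x_2x_1
\]
satisfy the shuffle relations, while the sign character does not.
\end{exa}

The iterated bracket has a well-known analogue for every Weyl group, compare~\cite{AM17}. Let $\Sigma_0$ be the apartment containing $o$.

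\begin{lemma}\label{l:lie}
There is a function $\mu$ on the chambers of $\Sigma_0$ with $\mu(c_+)=1$ that satisfies the shuffle relations.
\end{lemma}
\begin{proof}
View the chambers as cones in $\R^r$ and let $v_1,\dots,v_r$ be the basis dual to the simple roots. For $s\in\{\pm1\}^r$, let $c_s$ be the chamber that contains $\sum_j s_jt^jv_j$ for all small $t>0$. The $j$-th simple root has sign $s_j$ on $c_s$, so these chambers are distinct. Set $\mu(c_s)=s_1\cdots s_r$, and $\mu=0$ on all other chambers.

For a root $\beta$, let $j(\beta)$ be the least $j$ with $\beta(v_j)\neq0$. The sign of $\beta$ on $c_s$ depends only on $s_{j(\beta)}$, and roots with distinct values of $j(\beta)$ are linearly independent. If $\tau$ is non-empty, the roots vanishing on $\tau$ span a space of dimension less than $r$. So some index $j$ differs from $j(\beta)$ for all of them. Changing $s_j$ then preserves $\proj_\tau c_s$ and changes the sign of $\mu(c_s)$.
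\end{proof}

The group $W$ acts freely and analytically from the right on $\Opp=G/Z$.

\begin{lemma}\label{l:sym}
Let $\phi$ be a test function. Then the function
\[
 \phi^\mu(p)=\sum_{w\in W}\mu(wc_+)\cdot\phi(pw^{-1})
\]
on $\Opp$, extended by zero to $B\times B$, is a primitive test function.
\end{lemma}
\begin{proof}
It is locally Lipschitz with compact support in $\Opp$, hence a test function. On the apartment $g\Sigma_0$, the chamber $d=gxc_+$ with $x\in W$ satisfies $(d,-d)=(go)x$. Therefore
\[
 \phi^\mu(d,-d)=\sum_{w\in W}\phi\bigl((go)w\bigr)\cdot\mu(w^{-1}xc_+).
\]
This is a linear combination of $W$-translates of $\mu$, and the set of shuffle relations is $W$-invariant.
\end{proof}

\subsection{Cancellation}

\begin{prop}\label{p:cancel}
Let $\theta$ be a primitive test function and let $\lambda\colon k^\times\longrightarrow A$ be a non-trivial cocharacter. Let $z,z'$ be cycles such that all chambers in their supports are fixed by $\lambda(k^\times)$. Then $\langle\theta,z\otimes z'\rangle=0$.
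\end{prop}
\begin{proof}
Every pair in $\Opp$ lies in a unique apartment, so
\[
 \langle\theta,z\otimes z'\rangle=\sum_\Sigma\sum_{d\in\Sigma}z(d)\,z'(-d)\,\theta(d,-d).
\]
Let $\Sigma$ be an apartment with a non-zero summand. By Remark~\ref{r:facts}(i), $\lambda$ is a cocharacter of the maximal split torus belonging to $\Sigma$. Let $\tau$ be the non-empty simplex of $\Sigma$ whose interior contains the direction of $\lambda$.

Let $d,d'\in\Sigma$ be adjacent along a wall not containing $\tau$. The corresponding root $\beta$ satisfies $\langle\beta,\lambda\rangle\neq0$, so $\lambda(k^\times)$ normalises $U_\beta$ and centralises no non-trivial element of it. By Remark~\ref{r:facts}(iii), the only fixed chambers containing $d\cap d'$ are $d$ and $d'$. Since $z$ and $z'$ are cycles, we obtain $z(d)=-z(d')$ and $z'(d)=-z'(d')$.

Now let $d\in\Sigma$ be arbitrary, and set $e=\proj_\tau d$ and $e'=\proj_\tau(-d)$. Then $e'$ is opposite to $e$ in the star of $\tau$ in $\Sigma$, so it depends only on $e$. Minimal galleries from $d$ to $e$ and from $-d$ to $e'$ cross no wall containing $\tau$. Each of the remaining walls is crossed by exactly one of the two galleries. If $l$ is the number of these walls, it follows that
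\[
 z(d)\,z'(-d)=(-1)^l\,z(e)\,z'(e').
\]
So $z(d)z'(-d)$ is constant on the fibres of $\proj_\tau$, and the sum over $d\in\Sigma$ vanishes by the shuffle relations.
\end{proof}

\section{The Integrability Theorem}

In this section, we turn Proposition~\ref{p:cancel} into a uniform estimate and use it to construct invariant cross-ratios. We rely on the following inequality, due to \L ojasiewicz for archimedean fields~\cite[Corollary~2.6.7]{BCR98} and to Greenberg for non-archimedean ones~\cite[Theorem~1]{Gre66}.

\begin{thm}\label{t:loj}
Let $k$ be a local field and let $F_1,\dots,F_l$ be polynomials on $k^n$ with non-empty common zero set $X\subset k^n$. Then there are $C,s>0$ such that $\dist(x,X)\leq C\max_j|F_j(x)|^s$ for all $x$ in the closed unit ball.
\end{thm}

\subsection{Integrals over Torus Orbits}
Let $G$ be almost simple. To compactify the space of pairs of apartments, let $Y\subset B^W\times B^W$ be the set of all $y=((b_w),(b'_w))$ such that $b_w$ and $b_{ws_\alpha}$ have the same image in $B_{\{\alpha\}}$ for all $w\in W$ and $\alpha\in\Pi$, and likewise for $(b'_w)$. Here $s_\alpha$ is the reflection belonging to $\alpha$. The set $Y$ is Zariski closed and $G$-invariant. For $y\in Y$, both factors of
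\[
 \zeta(y)=\sum_{w}\sgn(w)\,b_w\otimes\sum_{w}\sgn(w)\,b'_w
\]
are cycles. Listing the chambers of an apartment gives an inclusion $\Opp^2\subset Y$ that is compatible with our earlier notation.

\begin{prop}\label{p:torus}
There is a constant $C$ such that for all primitive test functions $\theta$ and all $y\in Y$
\[
 \int_A|\langle\theta,t\zeta(y)\rangle|\,dt\leq C\cdot\Lip(\theta).
\]
\end{prop}
\begin{proof}
Represent the $2|W|$ components of $y$ by unit vectors in $k^n$ and let $x$ be their tensor product. Its coordinates $x_\iota$ satisfy $\max_\iota|x_\iota|=1$, and $A$ acts on them through characters $\chi_\iota$. Set
\[
 \delta(y)=\max_J\prod_{\iota\in J}|x_\iota| ,
\]
where $J$ runs over the sets of $r+1$ indices with affinely independent characters.

If $\delta(y)=0$, the characters of the non-zero coordinates lie in an affine hyperplane. Hence some non-trivial cocharacter fixes the line through $x$, and thus all components of $y$. By Proposition~\ref{p:cancel}, we get $\langle\theta,\zeta(y)\rangle=0$.

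We apply Theorem~\ref{t:loj} to multi-homogeneous equations for $Y$, together with the polynomials $\prod_{\iota\in J}x_\iota$. If $\delta(y)$ is small, it provides a zero of these polynomials whose components are close to our unit vectors, and in particular non-zero. This yields a point $y'\in Y$ with $\delta(y')=0$ at distance at most $C_1\delta(y)^s$ from $y$. For all other $y$, the same is true with a larger $C_1$, since we can let all components of $y'$ be $c_+$. Consequently,
\[
 |\langle\theta,\zeta(y)\rangle|\leq C_1|W|^2\cdot\Lip(\theta)\cdot\delta(y)^s\qquad\text{for all }y\in Y .
\]

It remains to bound $\int_A\delta(ty)^s\,dt$ independently of $y$. Let $J=\{\iota_0,\dots,\iota_r\}$. If $x_\iota=0$ for some $\iota\in J$, then $J$ does not contribute to $\delta(ty)$. Otherwise, its contribution is at most
\[
 \frac{\min_{\iota\in J}|\chi_\iota(t)x_\iota|}{\max_{\iota\in J}|\chi_\iota(t)x_\iota|}\leq\exp\bigl(-\|L_J(t)+\xi\|_\infty\bigr),
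\]
where $L_J(t)=(\log|\chi_{\iota_j}(t)/\chi_{\iota_0}(t)|)_{1\leq j\leq r}$ and $\xi=(\log|x_{\iota_j}/x_{\iota_0}|)_{1\leq j\leq r}$. The map $L_J$ is a proper homomorphism from $A$ onto $\R^r$ or onto a lattice in $\R^r$. So the integral of the $s$-th power of the right-hand side is bounded independently of $\xi$. Summing over $J$ finishes the proof.
\end{proof}

\begin{defn}
For a test function $\theta$ and $y\in\Opp^2$, define $\Phi^\theta_y\colon G\longrightarrow\R$ by
\[
 \Phi_y^\theta(g)=\langle g\theta,\zeta(y)\rangle=\langle\theta,g^{-1}\zeta(y)\rangle .
\]
\end{defn}

\begin{thm}[Integrability Theorem]\label{t:int}
If $\theta$ is a primitive test function, then
\[
 \sup_{y\in\Opp^2}\|\Phi^\theta_y\|_{L^1(G)}<\infty .
\]
\end{thm}
\begin{proof}
Since $Z/A$ is compact, there is a compact set $D\subset G$ such that $go\in\supp\theta$ implies $g\in DA$. For each $p\in\Opp\cap\supp\zeta(y)$, choose $x_p\in G$ with $p=x_po$. If $\langle\theta,g\zeta(y)\rangle\neq0$, then $g\in DAx_p^{-1}$ for one of these at most $|W|^2$ points. The groups $G$ and $A$ are unimodular, so integration over the cosets of $A$ gives
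\[
 \|\Phi_y^\theta\|_1\leq\vol(DA/A)\cdot\sum_p\ \sup_{x\in D}\int_A\bigl|\langle x^{-1}\theta,t\zeta(x_p^{-1}y)\rangle\bigr|\,dt .
\]
The functions $x^{-1}\theta$ with $x\in D$ are primitive and uniformly Lipschitz. Now apply Proposition~\ref{p:torus}.
\end{proof}

\subsection{Invariant Cross-Ratios}
Let $G=G_1\times\dots\times G_m$ be semi-simple and let $\theta=\theta_1\otimes\dots\otimes\theta_m$ be a product of primitive test functions. Apartment cycles of $G$ are products of apartment cycles of the factors. Thus $\Phi^\theta_y$, defined as before, is the product of the functions $\Phi^{\theta_i}_{y_i}$, and Theorem~\ref{t:int} holds for it as well.

\begin{cor}\label{c:kappa}
Let $V$ be a coefficient $G$-module and $v\in V$. Then the weak-$\ast$ integral
\[
 \kappa_v(y)=\int_G\Phi^\theta_y(g)\cdot gv\,dg
\]
defines an element $\kappa_v\in\CR(V)^G$ that depends linearly on $v$.
\end{cor}
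\begin{proof}
The map $\kappa_v$ is bounded by Theorem~\ref{t:int} and weak-$\ast$ measurable by Fubini's theorem. It is equivariant because $\Phi^\theta_{hy}(g)=\Phi^\theta_y(h^{-1}g)$. Set
\[
 \psi(b,b')=\iint\kappa_v\bigl((b,c),(b',c')\bigr)\,d\nu(c)\,d\nu(c').
\]
Let $y\in\Opp^2$ and $\zeta(y)=z\otimes z'$. By~\eqref{e:decomp}, for almost all $c,c'$ we have
\[
 \sum_{b,b'}z(b)\,z'(b')\,\Phi^\theta_{((b,c),(b',c'))}=\Phi^\theta_y .
\]
Hence $\widehat\psi=\kappa_v$.
\end{proof}

\section{Concentration near a Flat}

The support of $\Phi^\theta_y$ is in general unbounded, so its translates under a lattice might cancel. To exclude this, we choose $\theta$ and $y$ such that most of the mass of $\Phi^\theta_y$ lies close to a fixed compact subset of $N$. In this section, $G$ is almost simple. The constants implied by $O(\,\cdot\,)$ and $\asymp$ do not depend on the small parameters $\eps$ and $\rho$.

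\subsection{Small Apartments}
Fix a closed embedding of $\mathbf G$ into a general linear group such that $A$ is diagonal, and use the maximum norm on matrices. By Remark~\ref{r:facts}(ii), we have $\dist(uc_+,c_+)\asymp\|u-1\|$ for $u\in U^-$ near $1$. Under conjugation, $A$ acts on the non-zero entries of $u-1$ through non-empty sums of negative simple roots. If $u\in U_{-\alpha}$, these are positive multiples of $-\alpha$.

\begin{lemma}\label{l:small}
There is a constant $L$ such that for every sufficiently small $\rho>0$ there is a $y\in\Opp^2$ with the following property: The coefficient of $o$ in $\zeta(y)$ is $1$, and all other points of $\supp\zeta(y)$ have distance between $\rho$ and $L\rho$ from $o$.
\end{lemma}
\begin{proof}
For $u\in U^-$, write $u-1=u_1+u_2+\cdots$, where $u_j$ collects the entries belonging to sums of $j$ negative simple roots. The set
\[
 \Omega=\{uc_+\mid u\in U^-,\ u_1\neq0\}
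\]
is Zariski open in $B$. It meets $U_{-\alpha}c_+$ for each $\alpha\in\Pi$, since the differential of $u\longmapsto u_1$ is injective on $\mathfrak g_{-\alpha}$.

Let $w=s_{\alpha_1}\cdots s_{\alpha_l}\neq1$ be a reduced word. As $P^+s_\alpha P^+$ is dense in $P_{\{\alpha\}}$, the closure of $U^+wc_+$ contains $P_{\{\alpha_1\}}\cdots P_{\{\alpha_l\}}c_+$ and hence meets $\Omega$. So the condition $xwc_+\in\Omega$ defines a non-empty Zariski open subset of the affine space $U^+$. We choose $x\in U^+$ satisfying it for all $w\neq1$. Then $x\Sigma_0$ contains $c_+$, and all its other chambers lie in $\Omega$.

Let $\lambda$ be a cocharacter that has the same positive value $a$ on all simple roots. Then $\lambda(s)u\lambda(s)^{-1}-1=\sum_js^{-aj}u_j$. Thus, for large $|s|$, all chambers of $\lambda(s)x\Sigma_0$ other than $c_+$ have distance $\asymp|s|^{-a}$ from $c_+$. We take this as the first apartment, for a suitable $s$ with $|s|^{-a}\asymp\rho$. The second one is constructed in the same way around $c_-$.
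\end{proof}

Let $\Ball(\rho)$ be the closed ball of radius $\rho$ around $o$. Fix a compact set $D\subset G$ such that, for small $\rho$, the condition $go\in\Ball(\rho)$ implies $g\in DA$. Set
\[
 D(\rho)=\{x\in D\mid xo\in\Ball(\rho)\}\quad\text{and}\quad v(\rho)=\vol\bigl(D(\rho)A/A\bigr).
\]
Then $v(\rho)$ is the volume of $\Ball(\rho)$ for an invariant measure on $\Opp$. This measure is given by a nowhere vanishing analytic volume form, so $v(L\rho)\asymp v(\rho)$ for each fixed $L>0$. Finally, consider the integrable function
\[
 \omega\colon A\longrightarrow(0,1],\qquad\omega(t)=\min_{\alpha\in\Pi}\min\bigl(|\alpha(t)|,|\alpha(t)|^{-1}\bigr).
\]

\begin{lemma}\label{l:decay}
For each $L\geq1$ there is a constant $C$ such that the following holds for all sufficiently small $\eps$. Let $\theta$ be a test function, not necessarily primitive, with $\Lip(\theta)\leq L/\eps$, and let $y\in\Opp^2$. Suppose that $\theta$ and $\zeta(y)$ are supported in $\Ball(L\eps)$.
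\begin{enumerate}
\item For all $t\in A$, we have $|\langle\theta,t\zeta(y)\rangle|\leq C\,\omega(t)$.
\item For each compact $T\subset A$, the integral of $|\langle\theta,g\zeta(y)\rangle|$ over the complement of $D(L\eps)\,T\,D(L\eps)^{-1}$ in $G$ is at most $C\,v(\eps)\int_{A\setminus T}\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $\zeta(y)=z\otimes z'$, and suppose that $\omega(t)=|\alpha(t)|^{-1}$ with $\alpha\in\Pi$. We group the chambers of $z$ into pairs with the same image in $B_{\{\alpha\}}$. The two chambers of a pair have opposite signs. By Remark~\ref{r:facts}(ii), they are of the form $uc_+$ and $uxc_+$, where $u\in U^-$, $x\in U_{-\alpha}$ and $\|x-1\|=O(\eps)$. Their images under $t$ are $u_tc_+$ and $u_tx_tc_+$, where $u_t=tut^{-1}$ and $x_t=txt^{-1}$. Note that $\|x_t-1\|=O(\eps\,\omega(t))$.

Let $b'\in B$. If $\theta$ is non-zero at $(u_tc_+,b')$ or at $(u_tx_tc_+,b')$, then $u_t$ lies in a fixed compact set. In this case the two points have distance $O(\eps\,\omega(t))$. So in any case the two values of $\theta$ differ by $O(\omega(t))$, and (i) follows by summing over the pairs and over the chambers $b'$ of $tz'$. If $\omega(t)=|\alpha(t)|$, we argue in the same way with $z'$ and $U_\alpha$.

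(ii) Write each $p\in\supp\zeta(y)$ as $x_po$ with $x_p\in D(L\eps)$. The integrand vanishes unless $g=xtx_p^{-1}$ for some $p$, some $x\in D(L\eps)$ and some $t\in A$. In this case it equals $|\langle x^{-1}\theta,t\zeta(x_p^{-1}y)\rangle|$. Since $D$ is compact, $x^{-1}\theta$ and $x_p^{-1}y$ satisfy the assumptions of the lemma for a larger value of $L$. So the integrand is $O(\omega(t))$ by (i). Integration over the cosets of $A$ gives the claim.
\end{proof}

\subsection{Concentrated Cross-Ratios}

\begin{prop}\label{p:conc}
For each $\eta\in(0,1)$ there is a compact set $K\subset N$ such that for every open neighbourhood $\Nb$ of $K$ in $G$ there are a primitive test function $\theta$ and a point $y_0\in\Opp^2$ with the following properties:
\begin{enumerate}
\item We have $\int_{\Nb}|\Phi^\theta_{y_0}|>(1-\eta)\cdot\|\Phi^\theta_{y_0}\|_1$. In particular, $\Phi^\theta_{y_0}\neq0$.
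\item The map $\Opp^2\longrightarrow L^1(G)$, $y\longmapsto\Phi^\theta_y$, is continuous at $y_0$.
\item We have $\int_G\Phi^\theta_y=0$ for all $y\in\Opp^2$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{The test function.} For small $\eps$, let $\phi(p)=\max(0,1-\dist(p,o)/\eps)$. The primitive test function $\phi^\mu$ of Lemma~\ref{l:sym} agrees with $\phi$ on a neighbourhood of $o$ that does not depend on $\eps$. Choose $h\in U^-$ with $\|h-1\|\asymp\eps$, where the implied lower bound is so large that $h^{-1}\Ball(\eps)$ is disjoint from $\Ball(\eps)$. Set
\[
 \theta=\phi^\mu-h\phi^\mu .
\]
Then $\theta$ is primitive and $\theta\geq1/2$ on $\Ball(\eps/2)$. The element $h$ moves all points by $O(\eps)$. Hence there is a constant $L_1$ such that $\Lip(\theta)\leq L_1/\eps$ and $\theta$ is supported within distance $L_1\eps$ of the finite set $oW=No$. Property (iii) holds because $\Phi_y^{h\phi^\mu}(g)=\Phi_y^{\phi^\mu}(gh)$ and $G$ is unimodular.

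\emph{The lower bound.} Fix a compact neighbourhood $T_1$ of $1$ in $A$. Let $y_0$ be given by Lemma~\ref{l:small} for $\rho=L_2\eps$, where $L_2$ is a large constant. Consider $g\in D(\eps/2)T_1$. Then $go\in\Ball(\eps/2)$, and $g$ is bi-Lipschitz with a constant that depends only on $D$ and $T_1$. So, if $L_2$ is large enough, all points of $\supp g\zeta(y_0)$ other than $go$ have distance more than $L_1\eps$ from $o$. This distance is also $O(\eps)$, so for small $\eps$ they lie outside the support of $\theta$. Thus $\langle\theta,g\zeta(y_0)\rangle=\theta(go)\geq1/2$. Integration gives a constant $c>0$ with
\begin{equation}\label{e:lower}
 \|\Phi^\theta_{y_0}\|_1\geq\tfrac12\vol(T_1)\,v(\eps/2)\geq c\cdot v(\eps).
\end{equation}

\emph{The upper bound.} Let $n_w\in N$ be representatives of the elements of $W$. For a suitable constant $L$ and small $\eps$, we can write $\theta=\sum_wn_w\theta_w$, where each $\theta_w$ is supported in $\Ball(L\eps)$ and $\Lip(\theta_w)\leq L/\eps$. We may assume that $\zeta(y)$ is supported in $\Ball(L\eps)$ for all $y$ in a neighbourhood of $y_0$. For compact $T\subset A$, consider the compact set
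\[
 K(T,\eps)=\Bigl(\bigcup_{w\in W}n_w\,D(L\eps)\,T\,D(L\eps)^{-1}\Bigr)^{-1}.
\]
By Lemma~\ref{l:decay}(ii), there is a constant $C$, independent of $T$ and $\eps$, such that for all $y$ in this neighbourhood
\begin{equation}\label{e:upper}
 \int_{G\setminus K(T,\eps)}|\Phi^\theta_y|\leq C\,v(\eps)\int_{A\setminus T}\omega .
\end{equation}
Since $\Phi^\theta_y(g)$ is jointly continuous in $y$ and $g$, and $T$ is arbitrary, this implies~(ii).

Now fix $T$ such that $C\int_{A\setminus T}\omega<c\,\eta$. As $\eps\to0$, the compact sets $D(L\eps)$ decrease to $D\cap Z$. So the sets $K(T,\eps)$ decrease to a compact subset $K$ of $N$. Given $\Nb$, we choose $\eps$ so small that $K(T,\eps)\subset\Nb$. Then (i) follows from \eqref{e:lower} and~\eqref{e:upper}.
\end{proof}

\section{Bounded Cohomology of Lattices}

In this section, $G=G_1\times\dots\times G_m$ is a semi-simple group of rank $r$. We apply the cross-ratios of Proposition~\ref{p:conc} to induced modules.

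\subsection{The Non-Vanishing Theorem}
Let $\Gamma<G$ be a lattice and let $\Hil$ be a separable real Hilbert space with an orthogonal $\Gamma$-action. The induced module
\[
 E=\{f\in L^\infty(G;\Hil)\mid f(\gamma x)=\gamma f(x)\text{ for all }\gamma\in\Gamma\}
\]
carries the $G$-action $(gf)(x)=f(xg)$. Since $\Gamma\backslash G$ has finite volume, $E$ is contained in the Hilbert space of equivariant maps that are square-integrable over $\Gamma\backslash G$. On this Hilbert space, let $\pr_i$ be the orthogonal projection onto the $G_i$-fixed vectors. The $\pr_i$ commute with $G$ and with each other. As $\pr_if$ lies in the closed convex hull of $G_if$, they restrict to contractions of $E$. Hence $\pr=\prod_i(\id-\pr_i)$ is a bounded equivariant projection of $E$ onto
\[
 V=\{f\in E\mid \pr_if=0\text{ for all }i\}.
\]
This subspace is weak-$\ast$ closed, and it is totally ergodic by Example~\ref{e:hm}. By Theorems~\ref{t:tools}(ii) and~\ref{t:cr}, the Banach space $\CR(V)^G$ is therefore a topological direct summand of $H^{2r}_{cb}(G;E)\cong H_b^{2r}(\Gamma;\Hil)$.

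\begin{thm}\label{t:main}
Let $\Gamma<G$ be a lattice and let $\Gamma_0$ be its intersection with the centre of $G$. Let $\Hil$ be a separable orthogonal representation of $\Gamma$ with $\Hil^{\Gamma_0}\neq0$, for instance $\Hil=\R$. Then $\CR(V)^G$ is infinite-dimensional. In particular, $H_b^{2r}(\Gamma;\Hil)$ has an infinite-dimensional subspace on which the semi-norm is a norm.
\end{thm}

The assumption on $\Hil$ is necessary by Theorem~\ref{t:tools}(iii).

\begin{proof}
Let $n\geq1$. We first choose $x_1,\dots,x_n\in G$ such that for all $\gamma\in\Gamma$
\begin{equation}\label{e:generic}
 x_l^{-1}\gamma x_j\in N\quad\Longrightarrow\quad j=l\text{ and }\gamma\in\Gamma_0 .
\end{equation}
Almost every choice will do. For $j\neq l$, this is because $N$ is a null set and $\Gamma$ is countable. For $j=l$, let $\gamma$ have a non-central component $\gamma_i$. The normal closure of $\gamma_i$ is $G_i$, so $\{x\in G_i\mid x^{-1}\gamma_ix\in N\}$ is a proper Zariski closed subset of $G_i$, and hence null (Remark~\ref{r:facts}(iv)).

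Fix $\eta\in(0,1)$ with $(1-\eta)^m>1/2$. Let $K=\prod_iK_i\subset N$, where $K_i$ is given by Proposition~\ref{p:conc} for $G_i$. By~\eqref{e:generic}, the compact sets $\gamma x_jK$ and $x_lK$ are disjoint unless $j=l$ and $\gamma\in\Gamma_0$. Since $\Gamma$ is discrete, the same holds for a sufficiently small open neighbourhood $\Nb=\prod_i\Nb_i$ of $K$. We apply Proposition~\ref{p:conc} to each $\Nb_i$ and take products. This gives $\theta$ and $y_0$ such that $y\longmapsto\Phi^\theta_y$ is $L^1$-continuous at $y_0$, and such that $\Phi:=\Phi^\theta_{y_0}$ satisfies
\[
 \int_{\Nb}|\Phi|>\int_{G\setminus\Nb}|\Phi| .
\]
Moreover, the integral of $\Phi$ over each coset of each $G_i$ vanishes. Therefore the cross-ratios of Corollary~\ref{c:kappa} satisfy
\[
 \kappa_{\pr f}(y_0)=\Bigl(x\longmapsto\int_G\Phi(g)f(xg)\,dg\Bigr)\qquad\text{for all }f\in E .
\]
The right-hand side is a continuous function of $x$.

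Let $e\in\Hil^{\Gamma_0}$ be a unit vector. Define $f_j\in E$ by
\[
 f_j(\gamma x_jg)=\sgn\Phi(g)\cdot\gamma e\qquad\text{for }\gamma\in\Gamma,\ g\in\Nb,
\]
and by zero outside $\Gamma x_j\Nb$. This is well-defined because $\Phi$ and $e$ are invariant under $\Gamma_0$. The sets $\Gamma x_j\Nb$ are pairwise disjoint. Let $f=\sum_ja_jf_j$ with $\max_j|a_j|=a_l=1$. Then $\|f\|_\infty\leq1$ and
\[
 \Bigl\langle\int_G\Phi(g)f(x_lg)\,dg,\ e\Bigr\rangle\geq\int_{\Nb}|\Phi|-\int_{G\setminus\Nb}|\Phi|>0 .
\]
So $\kappa_{\pr f}(y_0)\neq0$. By continuity, $\kappa_{\pr f}$ is non-zero on a neighbourhood of $y_0$, and hence it is a non-zero element of $\CR(V)^G$. Thus $\kappa_{\pr f_1},\dots,\kappa_{\pr f_n}$ are linearly independent, and $n$ was arbitrary.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{c:lie}
Let $\Gamma$ be a lattice in a connected semi-simple Lie group with finite centre and real rank $r\geq1$. Then $H_b^{2r}(\Gamma;\R)$ has an infinite-dimensional subspace on which the semi-norm is a norm.
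\end{cor}
\begin{proof}
The quotient of the Lie group by its maximal compact normal subgroup is also the quotient of a real semi-simple group $G$ by its centre. So $\Gamma$ and a suitable lattice in $G$ have isomorphic quotients by finite normal subgroups. Their real bounded cohomologies are then isometrically isomorphic by the mapping theorem~\cite{Gr82}.
\end{proof}

\begin{cor}\label{c:rank}
Let $\Gamma<G$ be a lattice.
\begin{enumerate}
\item The space $H_b^q(\Gamma;\ell^2(\Gamma))$ is zero for $q<2r$ and infinite-dimensional for $q=2r$.
\item If each $G_i$ acts ergodically on $\Gamma\backslash G$, for instance if $m=1$, then
\[
 H_b^{2r}(\Gamma;\R)\cong H^{2r}_{cb}(G;\R)\oplus\CR\bigl(L_0^\infty(\Gamma\backslash G)\bigr)^G,
\]
where $L^\infty_0$ denotes the functions of integral zero. The second summand is infinite-dimensional.
\end{enumerate}
\end{cor}
\begin{proof}
In the first case, $E$ is contained in $L^2(G)$, which has no non-zero $G_i$-fixed vectors. So $E=V$. In the second case, $E=\R\oplus V$ and $V=L_0^\infty(\Gamma\backslash G)$. Both claims now follow from Theorems~\ref{t:cr} and~\ref{t:main}.
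\end{proof}

\begin{cor}\label{c:unitary}
There is an irreducible unitary representation $\pi$ of $G$ that is non-trivial on each $G_i$ and satisfies $H^{2r}_{cb}(G;\pi)\neq0$.
\end{cor}
\begin{proof}
Let $\Phi=\Phi^\theta_{y_0}$ be a product of functions as in Proposition~\ref{p:conc}. Since $\Phi\neq0$ in $L^1(G)$, there is an irreducible unitary representation $\pi$ with $\pi(\Phi)\neq0$. By Proposition~\ref{p:conc}(iii), no $G_i$ acts trivially. By irreducibility, no $G_i$ fixes a non-zero vector, so $\pi$ is totally ergodic. If $\pi(\Phi)v\neq0$, then $\kappa_v$ is non-zero near $y_0$, and Theorem~\ref{t:cr} applies.
\end{proof}

\begin{cor}\label{c:npc}
A closed connected Riemannian manifold $M$ of non-positive curvature is flat if and only if $H_b^q(M';\R)$ is finite-dimensional for all $q$ and all finite covers $M'$ of $M$.
\end{cor}
\begin{proof}
Flat manifolds have amenable fundamental groups. Conversely, by rank rigidity~\cite{Ba85,BS87} and Eberlein's splitting theorems~\cite{Eb96}, a finite cover $M'$ is diffeomorphic to a product of tori, closed locally symmetric spaces of non-compact type and closed rank one manifolds of dimension at least two. If $M$ is not flat, one of the last two kinds of factors occurs. After passing to a further finite cover, its real bounded cohomology is infinite-dimensional in some degree, by Corollary~\ref{c:lie} or by the theorem of Bestvina and Fujiwara~\cite{BF09}, respectively. This factor is a retract of $M'$, so its bounded cohomology embeds into that of $M'$.
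\end{proof}

\begin{rem}
We close with some groups to which Theorem~\ref{t:main} applies. Let $n\geq2$ and let $p$ be a prime.
\begin{enumerate}
\item The real bounded cohomology of $\SL_n(\Z)$ and of $\SL_n(\mathbb F_p[t])$ is infinite-dimensional in degree $2n-2$, and that of $\mathrm{Sp}_{2n}(\Z)$ in degree $2n$.
\item The real bounded cohomology of $\SL_n(\Z[1/p])$ and of $\SL_n(\Z[\sqrt2])$ is infinite-dimensional in degree $4n-4$.
\item A lattice in $\SL_n(\Q_p)$ has virtual cohomological dimension $n-1$, but its real bounded cohomology is infinite-dimensional in degree $2n-2$.
\end{enumerate}
In particular, no lattice in a semi-simple group is boundedly acyclic. Our construction produces no classes in degrees above $2r$, and we do not know whether the bounded cohomology of higher rank lattices is infinite-dimensional in all of those degrees.
\end{rem}

\end{document}
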